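\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fT}{\mathfrak T}
\newcommand{\ep}{\varepsilon}
\newcommand{\meas}{\mathrm{Leb}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Almost every smooth invariant graph is a KAM torus]{Almost every smooth invariant Lagrangian graph of a convex Hamiltonian is a KAM torus}
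\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
KAM theory bounds from below the volume filled by the invariant tori of a Hamiltonian system. We prove that, for convex Hamiltonians, the smooth invariant Lagrangian graphs that it misses have zero volume. Let $H$ be any $C^\infty$ Hamiltonian on $\TT^d\times\RR^d$ with positive definite Hessian in the momenta, and let $r>d$. Then almost every point that lies on an invariant Lagrangian graph of class $C^r$ lies on a $C^\infty$ torus whose flow is $C^\infty$ conjugate to a Diophantine linear flow. We assume no closeness to integrability, nothing about the dynamics on the graphs, and nothing about how they fit together. We deduce that the volume of these graphs equals the measure of the set of their cohomology classes, and that it is lower semicontinuous in $H$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

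A basic problem of Hamiltonian dynamics is to find how much of the phase space is occupied by quasi-periodic motion. Near an integrable system, KAM theory shows that most of it is \cite{Poschel}. Far from integrability one can use a-posteriori KAM theorems, which turn an approximate torus into a true one \cite{FHL17}. Figueras, Haro and Luque \cite{FHL} asked how abundant smooth quasi-periodic solutions are in a given non-perturbative system, and obtained effective lower bounds for families of circle diffeomorphisms.

Bounds of this kind count only tori on which the motion is smoothly conjugate to a Diophantine translation. On the circle, two global theorems show that nothing is lost. A smooth diffeomorphism with Diophantine rotation number is smoothly linearizable \cite{Herman79,Yoccoz}, and in a monotone family the Liouville rotation numbers occupy a null set of parameters \cite{Tsujii}.

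With several frequencies there is no such linearization theorem. A smooth diffeomorphism of $\TT^2$ can have a single Diophantine rotation vector and fail to be conjugate to a translation (see \cite{Herman83} and \cite[Section 2]{FK}). Moreover, every vector field $V$ on $\TT^d$ occurs on an invariant Lagrangian graph of a convex Hamiltonian, namely on the zero section for $H=V(x)\cdot p+|p|^2/2$. So the question of \cite{FHL} leads to the following one.

\begin{quote}
\emph{Can smooth invariant tori that are not KAM tori fill a set of positive volume?}
\end{quote}

For Lagrangian graphs of convex Hamiltonians we show that they cannot.

\begin{theorem*}
Let $H\in C^\infty(\TT^d\times\RR^d)$ have positive definite Hessian in the momenta, and let $r>d\ge2$. Almost every point in the union of the invariant Lagrangian graphs of class $C^r$ lies on a $C^\infty$ graph whose flow is $C^\infty$ conjugate to a Diophantine linear flow. The volume of this union equals the Lebesgue measure of the set of cohomology classes of these KAM tori, and it is lower semicontinuous with respect to $H$.
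\end{theorem*}

Thus the conclusion of Herman's global theorem holds in every dimension for almost every such torus. The result can also be read as an Arnold--Liouville theorem in which positive volume takes the place of first integrals.

The closest earlier results assume an invariant foliation. Arnaud and Xue \cite{AX} proved that if an open set has a Lipschitz foliation by invariant Lagrangian graphs of a Tonelli Hamiltonian, then the flow on each leaf is bi-Lipschitz conjugate to a linear flow. For a continuous foliation of the whole phase space, Arcostanzo, Arnaud, Bolle and Zavidovique \cite{AABZ} found KAM tori accumulating on the periodic leaves, and a residual set of strictly ergodic leaves. We ask for more regularity of each torus, but the tori may form a Cantor family, as they do in non-integrable systems, and no transversal regularity is assumed.

The proof has two parts. In Section~\ref{sec:single} we linearize a single torus that is well surrounded by other tori (Theorem~\ref{th:single}). Differences of generating functions give approximate angles on it, and a positive combination of them is an approximate Lyapunov function. The corresponding use of convex combinations of subsolutions is standard in weak KAM theory \cite{FS}. The difficulty is that these differences are not known to be small on the whole torus. We control them along one orbit, which starts at the minimum of the Lyapunov function. Near that orbit we find a small ball whose forward orbit is both open and closed, and this extends the control to the whole torus.

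In Section~\ref{sec:measure} we deduce the statements on volume (Theorem~\ref{th:measure}). They rely on Section~\ref{sec:hyp}, which shows that almost every torus satisfies the hypotheses of Theorem~\ref{th:single}. Section~\ref{sec:example} treats periodically forced systems.

As for regularity, the condition $r>d$ is what allows an orbit to equidistribute at the scale where the generating functions look like polynomials. For $d=2$ it matches the classical assumption $C^{2+\ep}$ for circle diffeomorphisms \cite{KT}. We do not settle the case of graphs that are only Lipschitz.

\section{Notation and preliminary results}\label{sec:notation}

Let $\TT^d=\RR^d/\ZZ^d$ with $d\ge2$, and let $H\in C^\infty(\TT^d\times\RR^d)$ have $\partial_{pp}H$ positive definite at every point. We write $\norm{\cdot}_k$ for the H\"older norm of order $k\geq0$ of a periodic function, and $\osc$ for the oscillation. We often use the interpolation inequality
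\begin{equation}\label{eq:interp}
\norm{f}_k\le C\norm{f}_0^{1-k/n}\norm{f}_n^{k/n},\qquad 0\le k\le n .
\end{equation}
Let $\cD$ be the set of $\omega\in\RR^d$ such that $\inf_{k\in\ZZ^d\setminus\{0\}}|k|^\tau|k\cdot\omega|>0$ for every $\tau>d-1$. It has full measure.

A \emph{$C^r$ torus} is an invariant Lagrangian graph of class $C^r$, that is, a set
\[
\Gamma_u=\{(x,Du(x)):x\in\TT^d\},
\]
where $u:\RR^d\to\RR$, $u(0)=0$, the gradient $Du$ is periodic and $C^r$, and $H(x,Du(x))$ is a constant $E(u)$. Its \emph{class} is $c(u)=\int_{\TT^d}Du\,dx$. The flow on $\Gamma_u$ projects to the flow of
\[
V_u(x)=\partial_pH(x,Du(x)).
\]
We call $\Gamma_u$ a \emph{KAM torus} if $u$ is $C^\infty$ and $D\theta\,V_u=\omega$ for some $\omega\in\cD$ and some $C^\infty$ diffeomorphism $\theta$ with $\theta-\id$ periodic. A torus with minimal flow is the closure of each of its orbits, so it coincides with any other torus that meets it.

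Fix a non-integer $r>d$ and $R>0$. Let $\cU$ be the set of all $u$ as above with $\norm{Du}_r\le R$, and put
\[
\cK=\{c(u):u\in\cU\},\qquad \cT=\bigcup_{u\in\cU}\Gamma_u .
\]
Both sets are compact, by the Arzel\`a--Ascoli theorem. We assume that $\cU$ is not empty.

For $u,u'\in\cU$ and $\xi=Du'-Du$, Taylor's formula gives
\begin{equation}\label{eq:basic}
V_u\cdot\xi=E(u')-E(u)-Q,\qquad
Q=\int_0^1(1-s)\,\partial_{pp}H(x,Du+s\xi)(\xi,\xi)\,ds .
\end{equation}
Here $\kappa|\xi|^2\le Q\le\kappa^{-1}|\xi|^2$, with $\kappa>0$ depending only on $H$ and $R$. A \emph{rotation vector} of $u$ is a limit point of $x_t/t$ as $t\to\infty$, where $x_t$ is an orbit of $V_u$ in $\RR^d$.

\begin{lemma}\label{lem:alpha}
There is a convex Lipschitz function $\alpha:\RR^d\to\RR$ such that, for all $u\in\cU$, we have $\alpha(c(u))=E(u)$ and every rotation vector of $u$ lies in the subdifferential $\partial\alpha(c(u))$.
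\end{lemma}

\begin{proof}
Averaging \eqref{eq:basic} along an orbit gives $(c(u')-c(u))\cdot\omega\le E(u')-E(u)$ for every rotation vector $\omega$ of $u$. Let $\alpha(y)$ be the supremum of $E(u)+(y-c(u))\cdot\omega$ over all such pairs $(u,\omega)$.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $\omega\in\cD$ and $\tau>d-1$. For all small $\ell>0$:
\begin{enumerate}
\item the set $\{t\omega:1\le t\le\ell^{-\tau}\}$ is $\ell$-dense in $\TT^d$;
\item if $T\ge\ell^{-\tau}$, any orbit $y+t\omega$, $0\le t\le T$, spends time at most $C\ell^dT$ in any ball of radius $\ell$, where $C$ depends only on $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take smooth probability densities $\chi$ and $\phi$, supported in the unit ball and in $[1/2,1]$ respectively, and let $L=\ell^{-\tau}$. The average of the periodization of $\ell^{-d}\chi(\cdot/\ell)$ along $t\omega-y$, with weight $\phi(t/L)/L$, differs from $1$ by at most
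\[
\sum_{k\ne0}|\hat\chi(\ell k)|\,|\hat\phi(Lk\cdot\omega)| .
\]
Choose $\tau'>d-1$ and $a>0$ with $(1+a)\tau'<\tau$. If $0<|k|\le\ell^{-1-a}$, then $L|k\cdot\omega|\ge\ell^{(1+a)\tau'-\tau}/C$. For the other $k$ we have $|\ell k|\ge\ell^{-a}$. Both transforms decay rapidly, so the sum tends to $0$. This proves (1).

By (1), a time shift of at most $T$ carries a given ball of radius $\ell$ into any ball $B(y',2\ell)$. So the time in (2) is at most the time spent in $B(y',2\ell)$ during $[0,2T]$. Averaging over $y'$ gives (2).
\end{proof}

We also need the quantitative Sard lemma for polynomials.

\begin{lemma}[Yomdin \cite{Yomdin,YC}]\label{lem:Yomdin}
Let $P:\RR^d\to\RR$ be a polynomial of degree at most $n$, let $Z$ be a cube of side $\ell$, and let $\Lambda>0$. Then $P(\{x\in Z:|DP(x)|\le\Lambda\})$ can be covered by $N(d,n)$ intervals of length $\Lambda\ell$.
\end{lemma}

\section{A linearization theorem for a single torus}\label{sec:single}

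The hypotheses of the next result involve only the classes and the energies of the tori in $\cU$.

\begin{theorem}\label{th:single}
Let $u\in\cU$, $c=c(u)$ and $V=V_u$. Assume:
\begin{itemize}
\item[$\fH_1$] The class $c$ is a Lebesgue density point of $\cK$.
\item[$\fH_2$] There are $\omega\in\RR^d$ and $C>0$ such that $\alpha(c+h)\le\alpha(c)+\omega\cdot h+C|h|^2$ for all $h$.
\item[$\fH_3$] We have $\omega\in\cD$.
\end{itemize}
Then:
\begin{itemize}
\item[$\fT_1$] Conjugacy: there is a diffeomorphism $\theta$, with $\theta-\id$ periodic, such that $D\theta\,V=\omega$. It is of class $C^k$ whenever $1\le k<(r+1)/(d+1)$.
\item[$\fT_2$] Transversal derivative: $u$ is the only element of $\cU$ of class $c$. For $u'\in\cU$ of class $c'\to c$,
\[
\norm{Du'-Du-D\theta^{\top}(c'-c)}_0=o(|c'-c|).
\]
\item[$\fT_3$] Gain of regularity: $Du$ is of class $C^{r'}$ for every $r'<r+(r-d)/(d+1)$.
\end{itemize}
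\end{theorem}

We compare $u$ with tori whose classes are at distance about $\Delta$ from $c$, where $\Delta=2^{-n}\to0$. Fix exponents
\[
1/r<b<1/d,\qquad d-1<\tau<1/b-1,
\]
and define two lengths and a time:
\[
\rho=1/\lceil\Delta^{-1/r}\rceil,\qquad\sigma=\Delta^b,\qquad T=\sigma^{-\tau}.
\]
They satisfy
\begin{equation}\label{eq:scales}
\Delta T=o(\sigma),\qquad\sigma=o(\rho).
\end{equation}

By $\fH_1$ we can choose, for each $\Delta$, functions $u_0,\dots,u_d\in\cU$ with classes $c+\Delta h_i$, so that
\[
h_i\to e_i\quad(1\le i\le d),\qquad h_0\to-(e_1+\dots+e_d),
\]
where $e_1,\dots,e_d$ is the standard basis. Let $u_{d+1}\in\cU$ be any further function whose class is $c+\Delta h_{d+1}$ with $|h_{d+1}|\le1$. From now on $\Delta$ is small. Constants $C$, and the symbols $O$ and $o$, are uniform in the choice of $u_{d+1}$.

Put $w_i=(u_i-u)/\Delta$. By \eqref{eq:basic}, Lemma~\ref{lem:alpha} and $\fH_2$,
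\begin{equation}\label{eq:w}
\norm{Dw_i}_r\le C/\Delta,\qquad V\cdot Dw_i=h_i\cdot\omega+\Delta(\beta_i-Q_i),
\end{equation}
where the $\beta_i$ are bounded constants and $\kappa|Dw_i|^2\le Q_i\le\kappa^{-1}|Dw_i|^2$. Define the approximate angles $\theta_\Delta:\RR^d\to\RR^d$ by
\[
h_i\cdot\theta_\Delta=w_i\qquad(1\le i\le d).
\]
Since $w_i-h_i\cdot x$ is periodic, so is $\theta_\Delta-\id$. The map $\theta_\Delta$ depends neither on $u_{d+1}$ nor on $b$ and $\tau$.

Take $\lambda_0=3$ and $\lambda_{d+1}=1$, and solve $\sum_{i=0}^{d+1}\lambda_ih_i=0$ for the remaining weights. Then all $\lambda_i$ lie in $[1,5]$, and $\sum\lambda_iw_i$ is periodic. Put
\[
\psi=\sum_i\lambda_iw_i-\min\sum_i\lambda_iw_i\ge0,\qquad G=\sum_i|Dw_i|^2 .
\]

\begin{lemma}\label{lem:orbit}
Every orbit $x_t$ of $V$ in $\RR^d$ satisfies, for $t\ge0$ and $0\le i\le d+1$,
\begin{align}
\psi(x_t)+\kappa\Delta\int_0^tG(x_s)\,ds&\le\psi(x_0)+C\Delta t,\label{eq:lyap}\\
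|w_i(x_t)-w_i(x_0)-t\,h_i\cdot\omega|&\le C(\psi(x_0)+\Delta t),\label{eq:driftw}\\
|\theta_\Delta(x_t)-\theta_\Delta(x_0)-t\omega|&\le C(\psi(x_0)+\Delta t).\label{eq:drift}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:w} we have $V\cdot D\psi\le C\Delta-\kappa\Delta G$, which gives \eqref{eq:lyap}. The left side of \eqref{eq:driftw} is at most $C\Delta t+\kappa^{-1}\Delta\int_0^tG$, and \eqref{eq:lyap} bounds this because $\psi\ge0$. The last estimate follows from \eqref{eq:driftw}.
\end{proof}

In the next two lemmas, $x_t$ is an orbit with $\psi(x_0)=0$, and $y_0=\theta_\Delta(x_0)$. By \eqref{eq:scales},
\begin{equation}\label{eq:minorbit}
\psi(x_t)=o(\sigma),\qquad\theta_\Delta(x_t)=y_0+t\omega+o(\sigma)\qquad(0\le t\le2T).
\end{equation}
Given a constant $C_1$, call a point $x$ \emph{good} if $|D\theta_\Delta(x)^{-1}|\le C_1$ and
\[
|Dw_i|+\rho|D^2w_i|\le C_1\quad\text{on }B(x,\rho),\text{ for all }i .
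\]

\begin{lemma}\label{lem:good}
There is $C_1$, independent of $\Delta$, such that $x_t$ is good for a set of times $t\in[0,T]$ of measure at least $T/4$.
\end{lemma}

\begin{proof}
By \eqref{eq:lyap} there is a constant $\Lambda$ such that the orbit spends time at least $3T/4$ in $S=\{G\le\Lambda\}$. By \eqref{eq:minorbit} and Lemma~\ref{lem:linear}, the following holds for each fixed $\ep>0$ and small $\Delta$, with $C$ independent of $\ep$:
\begin{itemize}
\item[$(*)$] If $\theta_\Delta(X)$ is covered by $n$ balls of radius $\ep\rho$, then the orbit spends time at most $Cn(\ep\rho)^dT$ in $X$.
\end{itemize}

Divide $\TT^d$ into $\rho^{-d}$ cubes $Z$ of side $\rho$. Let $P_i$ be the Taylor polynomial of $w_i$ of degree $\lfloor r\rfloor+1$ at the center of $Z$, and let $M_Z=\max_i\sup_Z|DP_i|$. On the $\rho$-neighborhood of $Z$,
\begin{equation}\label{eq:taylor}
|D(w_i-P_i)|+\rho|D^2(w_i-P_i)|\le C,\qquad|DP_i|+\rho|D^2P_i|\le CM_Z .
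\end{equation}
The first bound follows from \eqref{eq:w} and $\rho^r\le\Delta$. The second is the equivalence of norms on polynomials of bounded degree. Let $1/\ep$ be a large integer.

\medskip
\emph{Cubes with $M_Z>1/\ep$:} Divide $Z$ into subcubes of side $\ep\rho$. On a subcube that meets $S$, \eqref{eq:taylor} gives $|DP_i|\le C+C\ep M_Z\le C'\ep M_Z$ for all $i$. Consider polynomial maps of bounded degree with supremum $1$ on the unit cube. The measure of the set where such a map is at most $C'\ep$ tends to $0$ with $\ep$, uniformly in the map. This follows from compactness, since a nonzero polynomial has a null zero set. So at most $\eta(\ep)\ep^{-d}$ subcubes meet $S$, where $\eta(\ep)\to0$.

Let $Z'$ be one of them. On $S\cap Z'$ we have $|DP_i|\le C$, and $w_i-P_i$ oscillates by at most $C\ep\rho$ on $Z'$. By Lemma~\ref{lem:Yomdin}, each $w_i(S\cap Z')$ is covered by $C$ intervals of length $\ep\rho$. Hence $\theta_\Delta(S\cap Z')$ is covered by $C$ balls of radius $\ep\rho$. By $(*)$, the total time spent in $S$ within cubes of this kind is at most $C\eta(\ep)T$. We fix $\ep$ so that this is at most $T/4$.

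\medskip
\emph{Cubes with $M_Z\le1/\ep$:} Constants may now depend on $\ep$. By \eqref{eq:taylor}, $|Dw_i|+\rho|D^2w_i|\le C$ on the $\rho$-neighborhood of $Z$. Divide $Z$ into subcubes of side $\ep_1\rho$. Suppose that a subcube contains a point where the least singular value of $D\theta_\Delta$ is at most $\ep_1$. Then its image lies in a box with $d-1$ sides $C\ep_1\rho$ and one side $C\ep_1^2\rho$. This box is covered by $C\ep_1^{1-d}$ balls of radius $\ep_1^2\rho$. By $(*)$, the total time spent in all such subcubes is at most
\[
C(\ep_1\rho)^{-d}\,\ep_1^{1-d}\,(\ep_1^2\rho)^d\,T=C\ep_1T .
\]
We fix $\ep_1$ so that this is at most $T/4$. At all the remaining times in $S$ the point $x_t$ is good, for a suitable $C_1$.
\end{proof}

The next lemma passes from one orbit to the whole torus. We write $\varphi_t$ for the flow of $V$.

\begin{lemma}\label{lem:sweep}
There is a set $\Omega$, within distance $C\sigma$ of a good point, such that $\psi=o(\sigma)$ on $\Omega$ and
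\[
\bigcup_{0\le t\le T}\varphi_t(\Omega)=\TT^d .
\]
\end{lemma}

\begin{proof}
By the inverse function theorem there is $\rho_1=\rho/C$ such that $\theta_\Delta$ is bi-Lipschitz on $B(x,\rho_1)$ for every good $x$, with uniform constants. Divide $\TT^d$ into $O(\rho^{-d})$ cells of diameter at most $\rho_1/2$.

\medskip
\emph{Step 1: few cells lie over a typical angle.} For $y\in\TT^d$, let $n(y)$ be the number of cells that contain a good point $x$ with $\mathrm{dist}(\theta_\Delta(x),y)\le\rho$. Each cell is counted only for $y$ in a ball of radius $C\rho$. By Lemma~\ref{lem:linear}, the average of $n(y_0+s\omega)$ over $s\in[0,T]$ is bounded. So there is a constant $n_0$ such that $n(y_0+s\omega)\le n_0$ outside a set of $s$ of measure $T/20$.

\medskip
\emph{Step 2: returns in every direction.} Fix an integer $m>10n_0$ and put $\delta=1/(8\sqrt d)$. Let $v_1,\dots,v_{2d}$ be the vectors $\pm e_j$. Lemma~\ref{lem:linear}, with an exponent smaller than $\tau$, gives times $t_l$ and vectors $k_l\in\ZZ^d$ such that
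\[
1\le t_l=o(T),\qquad|t_l\omega-k_l-\sigma v_l|\le\delta\sigma .
\]
For $j\in J=\{0,\dots,m-1\}^{2d}$ put $t(j)=\sum_lj_lt_l=o(T)$. Let $F(s)$ be the proportion of $j\in J$ for which $x_{s+t(j)}$ is good. By Lemma~\ref{lem:good}, the average of $F$ on $[0,T]$ is at least $1/5$. So $F\ge1/10$ on a set of measure at least $T/10$. Choose $s$ in this set with $n(y_0+s\omega)\le n_0$.

By \eqref{eq:minorbit}, all the angles $\theta_\Delta(x_{s+t(j)})$ are within $O(\sigma)=o(\rho)$ of $y_0+s\omega$ in $\TT^d$. So the good points among the $x_{s+t(j)}$ lie in at most $n_0$ cells. One cell therefore contains good points $x_{s+t(j)}$ for all $j$ in a set $J'$ with
\[
\#J'\ge m^{2d}/(10n_0)>m^{2d-1}.
\]
For each $l$, the set $J'$ must then contain two elements that differ only in the $l$-th coordinate, say by $m_l\in\{1,\dots,m-1\}$.

\medskip
\emph{Step 3: the return maps.} Let $x_*\in\RR^d$ be a lift of one of the points indexed by $J'$. We use $\zeta=\theta_\Delta-\theta_\Delta(x_*)$ as a coordinate on $B(x_*,\rho_1)$. The lifts to this ball of the points indexed by $J'$ have $\zeta=O(\rho)$ and $\zeta\in\ZZ^d+O(\sigma)$. Hence they have $\zeta=O(\sigma)$. Let
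\[
\Omega=\{x\in B(x_*,\rho_1):|\zeta(x)|\le L\sigma\},
\]
where the constant $L\ge8\sqrt d\,m$ is so large that $\Omega$ contains them all. In the coordinate $\zeta$ the set $\Omega$ is a closed ball, and it lies within $C\sigma$ of $x_*$. Since $\psi\ge0$ and $|D^2\psi|\le C/\rho$ on $B(x_*,\rho)$, we have for $x\in\Omega$
\[
\psi(x)\le\psi(x)+\psi(2x_*-x)\le2\psi(x_*)+C\sigma^2/\rho=o(\sigma).
\]

Put $g_l(x)=\varphi_{m_lt_l}(x)-m_lk_l$ and $a_l=m_l\sigma$. By \eqref{eq:drift},
\begin{equation}\label{eq:return}
|\theta_\Delta(g_l(x))-\theta_\Delta(x)-a_lv_l|\le2\delta a_l\qquad(x\in\Omega).
\end{equation}
By Step 2, $g_l$ sends some point of $\Omega$ into $\Omega+\ZZ^d$, and \eqref{eq:return} shows that the integer translation is zero. On the sphere $|x-x_*|=\rho_1/2$ we have $|\zeta|\ge\rho/C$, so by \eqref{eq:return} the connected set $g_l(\Omega)$ does not meet this sphere. Hence $g_l(\Omega)\subset B(x_*,\rho_1/2)$. In the coordinate $\zeta$, the map $g_l$ is thus the translation by $a_lv_l$, up to an error of at most $2\delta a_l$.

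\medskip
\emph{Step 4: the forward orbit of $\Omega$ is open and closed.} For each $\zeta\in\Omega$ there is $l$ such that the closed ball of radius $2\delta a_l$ about $\zeta+a_lv_l$ lies in the interior of $\Omega$. Any $l$ works if $|\zeta|\le L\sigma/2$. Otherwise choose $l$ with $v_l\cdot\zeta\le-|\zeta|/\sqrt d$. Since $a_l\le|\zeta|/\sqrt d$, we get $|\zeta+a_lv_l|\le|\zeta|-4\delta a_l$, as required. So every point of $\Omega$ returns to $\Omega$, in $\TT^d$, at a time in $[1,T]$. Therefore
\[
X:=\bigcup_{t\ge0}\varphi_t(\Omega)=\bigcup_{0\le t\le T}\varphi_t(\Omega)
\]
is compact.

In the same way, for each $\zeta\in\Omega$ there is $l$ such that the closed ball of radius $2\delta a_l$ about $\zeta-a_lv_l$ lies in the interior of $\Omega$. The map $\zeta'\mapsto\zeta+\zeta'-g_l(\zeta')$ sends this ball into itself. By Brouwer's theorem, $\zeta=g_l(\zeta')$ for some interior point $\zeta'$ of $\Omega$. So $X=\bigcup_{t\ge0}\varphi_t(\mathrm{int}\,\Omega)$ is open. Since $\TT^d$ is connected, $X=\TT^d$.
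\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:single}]
Consider the periodic function $f=w_{d+1}-h_{d+1}\cdot\theta_\Delta$, which vanishes at $0$. It oscillates by $O(\sigma)$ on $\Omega$. By \eqref{eq:driftw} and \eqref{eq:drift}, it changes by $o(\sigma)$ along any orbit of length at most $T$ that starts in $\Omega$. Lemma~\ref{lem:sweep} gives $\norm{f}_0\le C\Delta^b$. Since $\norm{f}_{r+1}\le C/\Delta$, inequality \eqref{eq:interp} yields
\begin{equation}\label{eq:key}
\norm{w_{d+1}-h_{d+1}\cdot\theta_\Delta}_k\le C\Delta^{\gamma},\qquad\gamma=b-\frac{(b+1)k}{r+1}.
\end{equation}
Given $1\le k<(r+1)/(d+1)$, we take $b$ so close to $1/d$ that $\gamma>0$.

\bigskip
\emph{Conjugacy:} Apply \eqref{eq:key} with $u_{d+1}$ equal to each of the functions $u_1,\dots,u_d$ chosen at the scale $\Delta/2$. This gives $\norm{\theta_{\Delta/2}-\theta_\Delta}_k\le C\Delta^\gamma$. So $\theta_\Delta$ converges in $C^k$ to a map $\theta$ with $\theta-\id$ periodic. In particular $Dw_1,\dots,Dw_d$ are uniformly bounded, and \eqref{eq:w} gives $D\theta\,V=\omega$ in the limit.

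To see that $\theta$ is a diffeomorphism we argue as in \cite{RH}. Since $\theta\circ\varphi_t=\theta+t\omega$, the critical set of $\theta$ is compact and invariant. Its image in $\TT^d$ is compact, is invariant under a minimal flow, and is null by Sard's theorem. So the image is empty. Thus $\theta$ is a covering of $\TT^d$ homotopic to the identity, hence a diffeomorphism.

\bigskip
\emph{Transversal derivative:} Take $u_{d+1}=u'$ in \eqref{eq:key}, with $k=1$. For every small dyadic $\Delta\ge|c'-c|$ we get
\[
\norm{Du'-Du-D\theta^{\top}(c'-c)}_0\le C\Delta^{1+\gamma}.
\]
This proves both assertions of $\fT_2$.

\bigskip
\emph{Gain of regularity:} We smooth $u$ and perform one Newton step, in the spirit of \cite{Zehnder}. The linearized equation is solved by averaging along orbits.

Fix $0<a<(r-d)/(d+1)$ and then $\tau_1>d-1$ with $(1+a)\tau_1+2a\le r-1$. Put $T_1=\rho^{a+1-r}$. Let $U$ be obtained from $u$ by a smooth Fourier truncation of $u-c\cdot x$ at frequency $1/\rho$, and put
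\[
g=u-U,\qquad\tilde V=\partial_pH(x,DU),\qquad e=H(x,DU)-E(u).
\]
Then $\norm{D^jg}_0\le C\rho^{r+1-j}$ for $j\le2$. For $j\ge1$, both $\norm{D^j\tilde V}_0$ and $\norm{D^je}_0$ are at most $C_j\rho^{1-j}$. Let $\tilde\varphi_t$ be the flow of $\tilde V$.

\medskip
\emph{Step 1: the smoothed flow.} The maps $\theta_\Delta$ are uniformly bi-Lipschitz, and their derivatives are equicontinuous. By \eqref{eq:interp}, $\norm{D^2\theta_\Delta}_0\le C/\rho$. The formula for $Q$ in \eqref{eq:basic} then gives $\norm{DQ_i}_0\le C/\rho$ for $1\le i\le d$. By \eqref{eq:w}, the field
\[
W=D\theta_\Delta\tilde V-\omega=(D\theta_\Delta V-\omega)+D\theta_\Delta(\tilde V-V)
\]
satisfies $\norm{W}_0\le C\rho^r$ and $\norm{DW}_0\le C\rho^{r-1}$. So, for $0\le t\le T_1$, the flow $Y_t=\theta_\Delta\circ\tilde\varphi_t\circ\theta_\Delta^{-1}$ satisfies
\begin{equation}\label{eq:Y}
Y_t(y)=y+t\omega+O(\rho^{1+a}),\qquad DY_t=I+O(\rho^a).
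\end{equation}
For these $t$ it follows that $|D\tilde\varphi_t|\le L_1$, a constant. It also follows that $D\tilde\varphi_t$ oscillates by at most some $\eta=o(1)$ on balls of radius $\rho$.

\medskip
\emph{Step 2: its higher derivatives.} Fix an integer $N\ge2$ and let
\[
M(t)=1+\sup_{0\le s\le t}\rho^{N-1}\norm{D^N\tilde\varphi_s}_0,\qquad t\le T_1 .
\]
The bounds on $\tilde V$ give $M(1)\le C_N$. We interpolate on balls of radius $\rho$, after subtracting a constant from $D\tilde\varphi_s$. For $2\le j\le N$ and $s\le t$ this gives
\begin{equation}\label{eq:inter}
\rho^{j-1}\norm{D^j\tilde\varphi_s}_0\le C_N\,\eta^{1-\frac{j-1}{N-1}}M(t)^{\frac{j-1}{N-1}} .
\end{equation}
Now differentiate $N$ times the $K$-fold composition $\tilde\varphi_{Ks}=\tilde\varphi_s\circ\dots\circ\tilde\varphi_s$, where $Ks\le T_1$. Each term is a product of first derivatives and of $q\ge1$ derivatives of orders $j_1,\dots,j_q\ge2$, with $\sum_\nu(j_\nu-1)=N-1$. There are $K$ terms with $q=1$. In these the first derivatives combine into $N+1$ derivatives of the flow, each bounded by $L_1$. By \eqref{eq:inter}, every term with $q\ge2$ carries a factor $\eta$. Hence
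\[
M(Kt)\le1+\big(KL_1^{N+1}+C_{K,N}\,\eta\big)M(t)\le K^2M(t),
\]
if $K$ is fixed large and then $\Delta$ is small. Iterating gives $M(T_1)\le C_NT_1^2$. With \eqref{eq:inter} and the chain rule we obtain
\begin{equation}\label{eq:ephi}
\norm{e\circ\tilde\varphi_s}_N\le C_NT_1^2\rho^{-N}\qquad(0\le s\le T_1).
\end{equation}

\medskip
\emph{Step 3: the correction.} The equation $H(x,Du)=E(u)$ gives $\tilde V\cdot Dg=-e+O(\rho^{2r})$. We integrate this along $\tilde\varphi$ up to time $t$, and average over $t\in[0,T_1]$. With
\[
U_1=U+\int_0^{T_1}(1-s/T_1)\,e\circ\tilde\varphi_s\,ds,
\]
the result is
\[
u-U_1=\frac1{T_1}\int_0^{T_1}g\circ\tilde\varphi_t\,dt+O(\rho^{r+1+a}).
\]
The function $\hat g=g\circ\theta_\Delta^{-1}$ has size $O(\rho^{r+1})$ and Lipschitz constant $O(\rho^r)$. By \eqref{eq:Y}, the average above equals, up to $O(\rho^{r+1+a})$, the average of $\hat g$ along a linear orbit of length $T_1$. By Lemma~\ref{lem:linear}, any two linear orbits are $\rho^{1+a}$-close after a time shift of at most $\rho^{-(1+a)\tau_1}\le\rho^aT_1$. So their averages differ by $O(\rho^{r+1+a})$. Together with \eqref{eq:ephi}, this shows that
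\[
\osc(u-U_1)\le C\rho^{r+1+a},\qquad\norm{U_1-c\cdot x}_N\le C_N\rho^{-N-3r}.
\]
Normalize $U_1(0)=0$, and apply \eqref{eq:interp} to the difference of the functions $U_1$ at the scales $\Delta$ and $\Delta/2$. Since $N$ is arbitrary, these differences are summable in $C^k$ for every $k<r+1+a$. The limit of $U_1$ is $u$, which proves $\fT_3$.
\end{proof}

\section{A theorem for the measure of tori}\label{sec:measure}

Let $\cC\subset\RR^d$ be the set of classes of the KAM tori of $H$. The following is the precise form of the theorem in the introduction.

\begin{theorem}\label{th:measure}
Let $H\in C^\infty(\TT^d\times\RR^d)$ have $\partial_{pp}H$ positive definite, and let $r>d$. Then:
\begin{itemize}
\item[$\fT_1$] Linearization: almost every point in the union of the $C^r$ tori lies on a KAM torus.
\item[$\fT_2$] Measure of tori: for every Borel set $A\subset\RR^d$, the $C^r$ tori with class in $A$ fill a set of volume $\meas(\cC\cap A)$.
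\item[$\fT_3$] Persistence: let $A$ be open and $v<\meas(\cC\cap A)$. For every $H'$ close enough to $H$ in the compact-open $C^\infty$ topology, the $C^r$ tori of $H'$ with class in $A$ fill a set of volume greater than $v$.
\end{itemize}
\end{theorem}

Given a non-integer $r>d$ and $R>0$, let $\cR\subset\cK$ be the Borel set of classes that satisfy $\fH_1$, $\fH_2$ and $\fH_3$. For $c\in\cR$, Theorem~\ref{th:single} gives a unique $u_c\in\cU$ of class $c$, and a conjugacy $\theta_c$. We call $\Gamma_{u_c}$ a \emph{regular} torus. Proposition~\ref{prop:typical} below shows that regular tori cover almost all of $\cT$.

For $\fT_3$ only, we use P\"oschel's KAM theorem \cite{Poschel} in the following form. Given a positive definite matrix $S$, $r$ and $\ep>0$, there are $l$ and $\delta>0$ with the property below. Suppose that a $C^\infty$ Hamiltonian on $\TT^d\times\{|J|\le1\}$ is $\delta$-close in $C^l$ to $\omega'\cdot J+\frac12SJ\cdot J$, for some $\omega'\in\RR^d$. Then $C^r$ tori of slope at most $1$, with minimal flows, fill at least a proportion $1-\ep$ of its domain. The constants do not depend on $\omega'$. Indeed, the smallness condition involves only the Hessian and the Diophantine constants, and the measure of the excluded frequencies in a ball is bounded independently of its center.

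\begin{proof}[Proof of Theorem~\ref{th:measure}]
\emph{Linearization:} Choose non-integers $r_n\to\infty$ with $d<r_0\le r$ and $r_n<r_{n+1}<r_n+(r_n-d)/(d+1)$. Apply Proposition~\ref{prop:typical} with exponent $r_n$ and all integers $R$. Almost every point that lies on a $C^{r_n}$ torus then lies on a torus that is regular for this exponent. By Theorem~\ref{th:single}, that torus is $C^{r_{n+1}}$.

By induction, almost every point $z$ of the union of the $C^r$ tori lies, for every $n$, on a torus that is regular for the exponent $r_n$. All these tori equal the closure of the orbit of $z$. By minimality, their conjugacies differ by constants. So the torus and its conjugacy are $C^\infty$.

\bigskip
\emph{Measure of tori:} By the first part, it is enough to compute the volume of the KAM tori with class in $A$. Fix the exponent $r_0$ and a bound $R$. For each $x$, the map $c\mapsto Du_c(x)$ is injective on $\cR$, because distinct regular tori are disjoint. By Theorem~\ref{th:single}, it is differentiable relative to $\cR$, with invertible derivative $D\theta_c(x)^\top$. In particular it is Lipschitz on each of countably many pieces, so the area formula applies \cite[3.2.5]{Federer}. The regular tori with class in $A$ therefore have volume
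\[
\int_{\cR\cap A}\int_{\TT^d}|\det D\theta_c(x)|\,dx\,dc=\meas(\cR\cap A).
\]

Let $\cC_R$ be the set of classes of the KAM tori that belong to $\cU$. By the first part and Proposition~\ref{prop:typical}, the union of these tori differs from the union of the regular tori by a null set. The set $\cC_R\setminus\cR$ is null, by Lemma~\ref{lem:alpha}, the Lebesgue density theorem and Alexandrov's theorem on convex functions. The tori $\Gamma_{u_c}$ with $c\in\cR\setminus\cC_R$ meet almost every fiber in a null set. Since the Jacobian above does not vanish, $\cR\setminus\cC_R$ is null too. So the KAM tori in $\cU$ with class in $A$ have volume $\meas(\cC_R\cap A)$. Now let $R\to\infty$.

\bigskip
\emph{Persistence:} Let $\Gamma_u$ be a KAM torus of class $c\in A$. In the symplectic coordinates given by $\phi=\theta(x)$ and $p=Du+D\theta^\top I$,
\[
H=E+\omega\cdot I+\tfrac12S(\phi)I\cdot I+O(|I|^3),
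\]
with $S(\phi)$ positive definite. Since $\omega$ is Diophantine, the time-one map of a Hamiltonian quadratic in $I$ replaces $S(\phi)$ by its average. Put $I=\Delta J$ and divide $H-E$ by $\Delta^2$. The remainder is then $O(\Delta)$ in every $C^l$ norm.

Fix $\ep>0$. For each small $\Delta$, P\"oschel's theorem applies to all $H'$ close enough to $H$. It gives $C^r$ tori with minimal flows and total volume at least $(1-\ep)\meas(\bar B(c,\Delta))$. They are graphs in the original coordinates, and their classes lie in $\bar B(c,\Delta)$.

By Vitali's covering theorem, for small $\ep$ we can choose finitely many disjoint balls of this kind, contained in $A$, with total measure greater than $v/(1-\ep)$. Tori that come from different balls have different classes. Having minimal flows, they are disjoint, so their volumes add up to more than $v$.
\end{proof}

\section{Verification of the hypotheses for almost every torus}\label{sec:hyp}

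Hypotheses $\fH_1$ and $\fH_2$ exclude a null set of classes, and $\fH_3$ excludes a null set of frequencies. We must show that the corresponding tori have zero volume. We use an $L^2$ estimate of the type introduced by Evans and Gomes \cite{EG}, together with Minty's parameterization of a monotone graph \cite{AA}.

\begin{proposition}\label{prop:typical}
Almost every $z\in\cT$ lies on a torus $\Gamma_u$, with $u\in\cU$, that satisfies $\fH_1$, $\fH_2$ and $\fH_3$.
\end{proposition}

\begin{proof}
The flow preserves the finite measure $\meas|_{\cT}$. By Birkhoff's theorem, the limit $\omega(z)=\lim x_t/t$ exists on an invariant Borel set of full measure, to which we restrict. Let $c(z)$ be the lexicographically least element of the compact set $\{c(u):u\in\cU,\ z\in\Gamma_u\}$. Both functions are Borel and invariant, and $\omega(z)\in\partial\alpha(c(z))$.

The map $\Pi=(\id+\partial\alpha)^{-1}$ is defined and $1$-Lipschitz on $\RR^d$. Put $y(z)=c(z)+\omega(z)$, so that $c=\Pi y$ and $\omega=(\id-\Pi)y$. Let $\nu$ be the image of $\meas|_{\cT}$ under $y$, and define
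\[
q(y,y_0)=(\Pi y-\Pi y_0)\cdot\big((\id-\Pi)y-(\id-\Pi)y_0\big).
\]
Then $0\le q(y,y_0)\le|y-y_0|^2$.

\medskip
\emph{Step 1: a volume bound.} Fix a point $z_0$, with values $c_0$, $\omega_0$, $y_0$, and take $u_0\in\cU$ of class $c_0$. By \eqref{eq:basic}, the upper time average of $\kappa|p-Du_0(x)|^2$ along the orbit of $z$ is at most
\[
\alpha(c_0)-\alpha(c(z))-(c_0-c(z))\cdot\omega(z)\le q(y(z),y_0).
\]
The set $X=\{z:q(y(z),y_0)\le\delta^2\}$ is invariant, so $\int_X|p-Du_0|^2\le\kappa^{-1}\delta^2\meas(X)$. At least half of $X$ therefore lies in $\{|p-Du_0|^2\le2\delta^2/\kappa\}$, which has volume $C\delta^d$. Thus
\begin{equation}\label{eq:volume}
\nu\{y:q(y,y_0)\le\delta^2\}\le C\delta^d .
\end{equation}
In particular $\nu(B(y_0,\delta))\le C\delta^d$ for every $y_0$ in the range of $y$. So $\nu$ has a bounded density $\mu$.

\medskip
\emph{Step 2: non-degeneracy.} For $\nu$-almost every $y_0$, the point $y_0$ is a Lebesgue point of $\mu$ with $\mu(y_0)>0$, and $\Pi$ has a derivative $M$ there. Then
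\[
q(y_0+\xi,y_0)=q_0(\xi)+o(|\xi|^2),\qquad q_0(\xi)=M\xi\cdot(I-M)\xi\ge0 .
\]
Letting $\delta\to0$ in \eqref{eq:volume}, we get for every $L$
\[
\mu(y_0)\,\meas\{|\xi|\le L:q_0(\xi)\le1/2\}\le C .
\]
So $q_0$ is positive definite, and both $M$ and $I-M$ are invertible.

\medskip
\emph{Step 3: conclusion.} By the area formula, the Jacobian of a Lipschitz map vanishes almost everywhere on the preimage of a null set. By Steps 1 and 2, the preimages of null sets under $\Pi$ and under $\id-\Pi$ are therefore $\nu$-null. So, for almost every $z$, the class $c(z)$ is a density point of $\cK$, the function $\alpha$ has a second order expansion at $c(z)$, and $\omega(z)\in\cD$. Since $\alpha$ is Lipschitz, the expansion implies $\fH_2$ with $\omega=\omega(z)$.
\end{proof}

\section{Application to periodically forced systems}\label{sec:example}

Let $h(t,x,p)$ be a $C^\infty$ Hamiltonian on $\TT\times\TT^n\times\RR^n$ with $\partial_{pp}h$ positive definite. An example is $|p|^2/2+\ep W(t,x)$, with $\ep$ of any size. Here a $C^r$ torus is a graph $p=\partial_xu(t,x)$, where $Du$ is periodic and $C^r$, and $\partial_tu+h(t,x,\partial_xu)$ is constant.

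\begin{corollary}
If $r>n+1$, then almost every point in the union of the $C^r$ tori of $h$ lies on a $C^\infty$ torus whose flow is $C^\infty$ conjugate to a linear flow with frequency $(1,\omega)\in\cD$.
\end{corollary}

\begin{proof}
The autonomous Hamiltonian $H=\exp(p_0+h)$ on $\TT^{n+1}\times\RR^{n+1}$ has positive definite Hessian in $(p_0,p)$. Each torus of $h$ lifts to the tori $\{p_0=\partial_tu+s,\ p=\partial_xu\}$ of $H$, with $s\in\RR$. On each of these, the flow of $H$ is the flow of $h$ run at a constant speed. The statement follows from Theorem~\ref{th:measure} and Fubini's theorem.
\end{proof}

For $n=1$, almost every invariant graph of class $C^{2+\ep}$ is therefore $C^\infty$. Circle map theory gives a $C^1$ conjugacy on such a graph for almost every frequency, but it does not improve the regularity of the graph.

\section{Final remarks}

\emph{Optimality of KAM lower bounds}. By the proof of Theorem~\ref{th:measure}, any number below the volume of the smooth tori is exceeded by applying the local KAM theorem around finitely many tori. So, for convex Hamiltonians, the restriction to Diophantine linearizable tori in the program of \cite{FHL} costs no volume among smooth Lagrangian graphs. The proof gives no bound on how many tori are needed.

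\bigskip
\emph{On the assumptions}. The example $H=V(x)\cdot p+|p|^2/2$ shows that ``almost every'' cannot be replaced by ``every''. Convexity cannot simply be dropped: if $\omega$ is Liouville, $H=\omega\cdot p$ is foliated by smooth tori and has no KAM torus. For Tonelli Hamiltonians, an invariant Lagrangian submanifold that is Hamiltonian isotopic to a Lagrangian graph is itself a graph \cite{Arnaud}, so the theorem covers these submanifolds. It does not cover the secondary tori inside resonances.

\bigskip
\emph{Tori of low regularity}. By Theorem~\ref{th:measure}, almost every point on a Lipschitz invariant Lagrangian graph lies either on a KAM torus or only on graphs that are not $C^r$ for any $r>d$. We do not know whether the second possibility can have positive volume, even for $d=2$.

\end{document}
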